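\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage{fullpage}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\op}{\operatorname}
\newcommand{\Wh}{\op{Wh}}
\newcommand{\cl}{\op{cl}}
\newcommand{\gyr}{\op{gyr}}
\newcommand{\res}{\op{res}}
\newcommand{\Fix}{\op{Fix}}

\newtheorem{Thm}{Theorem}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Ex}[Thm]{Example}
\newtheorem{Rem}[Thm]{Remark}

\title{Cyclic powers of the string coproduct determine Reidemeister torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a sequence of cyclically equivariant string topology operations, starting with the string coproduct, and show that they transform under a homotopy equivalence by the $p$-adic logarithm of its Whitehead torsion. If the fundamental group is finite and acts trivially on the rational homology of the universal cover, they detect the Whitehead torsion up to elements of finite order, and not just its Dennis trace. As a consequence, string topology classifies lens spaces, and all spherical space forms, in every dimension: a homotopy equivalence commutes with the operations on integral loop homology if and only if it is homotopic to an isometry. For fake lens spaces it commutes with them if and only if it is simple.
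\end{abstract}

\maketitle

\section{Introduction}
Let $M$ be a closed oriented manifold of dimension $d$ and $LM$ its free loop space. One of the motivations for string topology \cite{ChasSullivan, Sullivan} was to find algebraic structure that sees more of $M$ than its homotopy type. The string product does not \cite{CKS, Crabb}. Naef \cite{Naef} discovered that the string coproduct of Sullivan and Goresky--Hingston \cite{GH},
$$
\Delta \colon H_\bullet(LM) \to H_{\bullet+1-d}(LM \times LM, M \times LM \cup LM \times M),
$$
does: it separates two homotopy equivalent lens spaces of order $7$. In fact it separates all non-homeomorphic $3$-dimensional lens spaces \cite{NRW}. Naef also conjectured that a homotopy equivalence $f$ changes $\Delta$ by a term built from the Dennis trace $d\log\tau(f)$ of its Whitehead torsion. This was proved by Naef--Safronov \cite{NS} and, in a variant form, by Kenigsberg--Porcelli \cite{KP}. See \cite{Sumoto} for the cobracket and \cite{Clivio} for computations on space forms.

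These results also put a bound on what the coproduct can do. For a lens space the Dennis trace takes values in a finite group, whereas the Whitehead group is free abelian. So most of the torsion is lost, and in high dimensions the coproduct does not classify lens spaces (Example \ref{ex}). We show that the lost part is recovered by further operations of the same kind. Take $n$ loops $\gamma_0, \dots, \gamma_{n-1}$ and look for \emph{necklaces}, that is, for times $t$ with
$$
\gamma_i(t) = \gamma_{i+1}(0) \qquad \text{for all } i \in \Z/n .
$$
The arcs $\gamma_i|_{[0,t]}$ then form one loop and the arcs $\gamma_i|_{[t,1]}$ form another. This defines the \emph{necklace coproduct} $\Delta_n$, which is equivariant for the cyclic group $C_n$ and is the string coproduct for $n=1$. We use it in two ways. On integral chains it gives a power operation $\delta_n$ on $H_\bullet(LM)$. On a class $x \in \pi_0(LM^{-TM})$, the stable homotopy version of $H_d(LM)$, the necklaces form circles, and we count how $C_n$ rotates them. For $n = p^r$ this gives \emph{gyration numbers} $w_n(x)$ modulo $n$, one for each pair of nontrivial conjugacy classes in a chosen finite quotient $G$ of $\pi_1(M)$.

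For every homotopy equivalence $f$ and every prime $p \nmid 2|G|$ we prove (Theorem \ref{thm:formula})
\begin{equation}
\label{eqn:main}
w_n(f_*x) - w_n(x) \equiv \sum_{g \neq 1} \Gamma(\tau(f))_g \, \big( z^n g \otimes g^{-1} - g \otimes z^n g^{-1} \big) \pmod n .
\end{equation}
The sum is over conjugacy classes, $z \in \Z[G]$ counts the loops of $x$ based at a given point, and $\Gamma = (1 - \frac{1}{p}\Phi)\log$ is the $p$-adic logarithm of Oliver and Taylor \cite{Oliver}. This has the shape of Naef's formula with $\log$ in place of $d\log$, and $\log$ is injective modulo elements of finite order. For finite $\pi_1(M)$ we determine exactly which homotopy equivalences preserve the gyration numbers (Theorem \ref{thm:detect}). In the classical setting of Reidemeister torsion, where $\pi_1(M)$ acts trivially on $H_\bullet(\tilde M;\Q)$, they are those for which $\tau(f)$ has finite order. For space forms ordinary homology is already enough (Theorem \ref{thm:spaceforms}): \emph{a homotopy equivalence of spherical space forms commutes with all $\delta_n$ if and only if it is homotopic to an isometry.} We do not decide whether the $\Delta_n$ see any Whitehead torsion of finite order.

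Several ideas are borrowed. Expressing the defect of the coproduct through the fixed points of a deformation retraction is the method of \cite{KP}, which builds on Geoghegan--Nicas \cite{GN}. We use periodic points instead, encoded by Fuller's map \cite{Fuller} as in \cite{MP}. The resulting class should be the image of $\tau(f)$ under the cyclotomic trace \cite{BHM}, but we neither prove nor use this. Gyration numbers are modelled on those of Boyle--Krieger \cite{BK} in symbolic dynamics, and testing on torus actions is taken from \cite{Naef}.

We begin by defining the operations and computing the gyration numbers of lens spaces. Next we prove a transformation formula with an unknown correction term that depends only on the Whitehead torsion, and we pin this term down by comparing with the lens space calculation. The last section treats ordinary homology and space forms. The appendix contains the properties of the fixed point index and one product formula.

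\tableofcontents

\section{Necklace coproducts}
Throughout, $M$ is a connected finite CW complex, for instance a triangulated closed manifold. The generator $\sigma$ of $C_n$ acts on tuples indexed by $\Z/n$ by $(\sigma y)_i = y_{i+1}$, and on loops by $(\sigma\nu)(s) = \nu(s + \frac1n)$. We put
$$
Y(M) = LM/M \wedge LM/M,
$$
with $\sigma$ acting as $(\sigma, \sigma^{-1})$. We write $\{-,-\}^{C_n}$ for genuine equivariant stable maps and $\pi_1^{C_n}(Y) = \{S^1, Y\}^{C_n}$. Intersections are counted with the fixed point index. Its properties (I1)--(I5) are listed in Appendix \ref{app:index}.

\subsection{Definition}
Let $\E(M)$ be the spectrum of sections of the bundle of spectra over $M$ with fibres $\Sigma^\infty_+ \Omega_m M$. For a closed manifold, Atiyah duality identifies $\E(M)$ with the Cohen--Jones spectrum $LM^{-TM}$ \cite{CJ, Crabb}, and an orientation gives $H_k(\E(M)) = H_{k+d}(LM)$. A homotopy equivalence $f \colon M \to M'$ induces an equivalence $f_* \colon \E(M) \to \E(M')$, since both sides map by equivalences to the sections over $M$ of $\Sigma^\infty_+\Omega_{f(m)}M'$. If $f$ preserves orientations, naturality of the cap product shows that $f_*$ is the usual map on loop homology.

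A \emph{family} is a stable map $x \colon \Sigma^{-l}B \to \E(M)$, where $B$ is a finite pointed complex. After suspending $B$, it is given by a pointed map $v \colon B \wedge M_+ \to S^l = \R^l \cup \infty$ and by loops $\gamma(b,m)$ based at $m$, which depend continuously on $(b,m)$ in the closure of $\{v \neq \infty\}$. For $b \in B^n$, $t \in (0,1)$ and $m \in M^n$ with all $v(b_i,m_i) \neq \infty$, put $\gamma_i = \gamma(b_i,m_i)$ and
$$
F_{b,t}(m)_i = \gamma_{i-1}(t).
$$
The fixed points of $F$ are the necklaces. For a necklace let $\alpha$ be the loop which runs through $\gamma_i|_{[0,t]}$ on $[\frac in, \frac{i+1}n]$, and let $\beta$ be the loop which runs through $\gamma_i|_{[t,1]}$ on $[-\frac{i+1}n, -\frac in]$. We label the necklace by
$$
(v(b_i,m_i))_i \wedge \alpha \wedge \beta \in (S^l)^{\wedge n} \wedge Y(M).
$$
The label is equivariant. It tends to the base point when $t \to 0$, when $t \to 1$, and when some $v(b_i,m_i) \to \infty$. The \emph{necklace coproduct} of $x$ is the index
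$$
\Delta_n(x) \in \{ B^{\wedge n} \wedge S^1, \ (S^l)^{\wedge n} \wedge Y(M) \}^{C_n}.
$$
By (I1) it depends only on the homotopy class of $x$, is natural in $B$, and is compatible with suspension. For $x \in \pi_0\E(M)$ we have $B = S^l$ and hence $\Delta_n(x) \in \pi_1^{C_n}(Y(M))$.

\begin{Rem}
Suppose that $M$ is a closed manifold, $B$ is a sphere and $v$ is transverse to $0$. Then $x$ corresponds to the cycle $\gamma \colon N = v^{-1}(0) \to LM$. If the necklace equations are transverse, (I4) says that $\Delta_n(x)$ is represented by the manifold of necklaces in $N^n \times (0,1)$, mapped to $LM \times LM$ by $(\alpha,\beta)$. For $n = 1$ this is the transverse description of the string coproduct used in \cite{Naef}.
\end{Rem}

\subsection{Homology}
For a complex $A$ of $\Z[C_n]$-modules let $\HH_j(A) = \pi_j(A^{hC_n})$ be the group of maps $\Z[j] \to A$ in the derived category. For a $C_n$-space we apply this to its integral chains, reduced if the space is pointed.

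Let $\xi \in H_k(\E(M))$ with $k$ even. Choose a family $x$ with $l$ even and a class $b \in \tilde H_{k+l}(B)$ that maps to $\xi$. Then $b^{\otimes n} \in \HH_{n(k+l)}(B^{\wedge n})$, and applying $\Delta_n(x)$ gives
$$
\delta_n(\xi) \in \HH_{nk+1}(Y(M)).
$$
This does not depend on the choices, because $\E(M)$ is a filtered colimit of finite spectra. For a closed oriented manifold, $\delta_n$ is thus an operation on $H_{k+d}(LM)$.

\subsection{Gyration numbers}
For a $C_n$-space $\Lambda$, the tom Dieck splitting \cite{tD} reads
\begin{equation}
\label{eqn:tD}
\pi_1^{C_n}(\Lambda_+) = \bigoplus_{j \mid n} \pi_1^s\big( (\Lambda^{C_j})_{h(C_n/C_j)\,+} \big).
\end{equation}
An element of the $j$-th summand is represented by an equivariant map $V \to \Lambda$, where $V$ is a closed $1$-manifold with a free action of $C_n/C_j$, and $V/C_n$ is stably framed.

Let $n = p^r > 1$ be a prime power. The summands with $j > 1$ then make up the classes inflated from $C_n/C_p$. Define
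$$
\gyr \colon \pi_1^{C_n}(\Lambda_+) \to H_1(BC_n) = \Z/n
$$
to be zero on these, and to be the total monodromy of $V \to V/C_n$ for $j = 1$. We fix the overall sign in Section \ref{sec:torus}. For a finite set $T$ with trivial action we apply this to each point and obtain $\gyr \colon \pi_1^{C_n}(T_+) \to \Z/n[T]$.

Now fix a homomorphism from $\pi_1(M)$ to a finite group $G$. Let $\cl G$ be the set of conjugacy classes, and let $L_gM$ be the space of loops of class $g$. For a ring $R$, let $\bar R[\cl G]$ be the quotient of $R[\cl G]$ by the class of $1$. We write $a_g$ for the coefficient of $g$ in $a$. Recording the classes of the two loops gives a map $Y(M) \to (\cl G \setminus 1)^2_+$, which sends a pair to the base point if one of its classes is trivial. For $x \in \pi_0\E(M)$ we set
$$
w_n(x) = \gyr \Delta_n(x) \in \overline{\Z/n}[\cl G] \otimes \overline{\Z/n}[\cl G].
$$
Restricting $x$ to a point of $M$ gives an element of $\Z[\pi_1(M)]$, which is invariant under conjugation. Its image $z(x) \in \Z[G]$ is central if $\pi_1(M) \to G$ is onto, and we assume this whenever $z(x)$ is used. Central elements act on $\Z[\cl G]$ by multiplication.

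\section{Lens spaces}
Let $G$ be cyclic of order $m$, acting on $\C^e$, $e \geq 2$, by faithful characters $\chi_1, \dots, \chi_e$. Let $L = S^{2e-1}/G$. The $i$-th coordinate circle of $L$ represents the element $h_i \in G$ with $\chi_i(h_i) = \exp(2\pi\sqrt{-1}/m)$, and the Reidemeister torsion of $L$ is
$$
R(L) = (h_1 - 1) \cdots (h_e - 1).
$$
A homotopy equivalence $f \colon L \to L'$ that induces the identity on $G$ has $\chi(\tau(f)) = \chi(R(L'))/\chi(R(L))$, up to roots of unity, for all characters $\chi \neq 1$ \cite[\S 12]{Milnor}. In this section $n = p^r$ and $p$ is any prime.

\subsection{Torus actions}
\label{sec:torus}
A section of $LL \to L$ is a family with $B = S^0$ and $l = 0$. Given $z \in G$, choose integers $K_i > 0$ with $z = h_i^{K_i}$, and increasing diffeomorphisms $a_i \colon [0,1] \to [0,K_i]$. Let $x_z$ be the section whose loop at $y$ is
$$
t \mapsto \big( \exp(2\pi\sqrt{-1}\, a_i(t)/m)\, y_i \big)_i .
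$$
These loops have class $z$. The homotopy class of $x_z$ does not depend on the $a_i$. So we may assume that for $0 < t < 1$ at most one of the numbers $na_i(t)$ is an integer.

A necklace through $y$ needs $na_i(t) \in \Z$ for every $i$ with $y_i \neq 0$. The necklaces therefore form one circle for each pair $(i,j)$ with $0 < j < nK_i$, namely the $i$-th coordinate circle at the time when $na_i(t) = j$. Its two loops have classes $h_i^j$ and $z^nh_i^{-j}$.

We compute the index of this circle. The torus acts by unitary maps on the normal bundle of the coordinate circle, so scaling the normal directions down to zero creates no new necklaces. By (I1) and (I3) we may thus replace $L$ by the coordinate circle $\R/\Z$, on which the necklace equations are $y_k - y_{k-1} - a = 0$ for $k \in \Z/n$, with $a$ near $j/n$. They are transverse. On the trivial summand of $\R^n$ their derivative is $-da$. On its complement the derivative is $1 - \sigma^{-1}$, which is joined to the identity by the equivariant isomorphisms $1 - s\sigma^{-1}$. By (I4) the index is therefore the circle $\R/\Z$ with a translation invariant framing, on which $\sigma$ acts as rotation by $j/n$. Its orientation does not depend on $n$ or $j$. If $p \mid j$ this class is inflated. Otherwise the rotation by $1/n$ is $\sigma^{1/j}$, and we fix the sign of $\gyr$ so that the gyration is $+1/j$. Adding up,
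\begin{equation}
\label{eqn:lens}
w_n(x_z) = \sum_{a \in G} W_a \; a \otimes z^na^{-1}, \qquad \text{where } W = \sum_{i=1}^e \ \sum_{\substack{0 < j < nK_i \\ p \nmid j}} \frac{h_i^j}{j} \in \Z/n[G].
\end{equation}

Other sections give almost the same answer.
\begin{Lem}
\label{lem:sections}
If $x$ and $x'$ are sections of $LL \to L$ whose loops have the same class $z$, then $2m\,(w_n(x') - w_n(x)) = 0$.
\end{Lem}
\begin{proof}
Let $P$ be the group of homotopy classes of sections by contractible loops. Its order divides $2m$, since the only groups that enter in obstruction theory are $H^{2e-2}(L;\Z) = \Z/m$ and $H^{2e-1}(L;\Z/2)$. We have $x' \simeq x * y$ for some $y \in P$. For the concatenation $x * y$, the necklaces at $t = \frac12$ have contractible $\beta$. So by (I2) the two halves of the time interval can be counted separately. The first half gives $w_n(x)$. The second consists of the necklaces of $y$, labelled by $(z^n[\alpha], [\beta])$, and gives a term $c(y)$ that depends only on $y$ and $z$. Applying this twice shows that $c$ is a homomorphism on $P$.
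\end{proof}

\subsection{Logarithms}
Let $\log_p$ be the $p$-adic logarithm. On $p$-adic units it vanishes exactly at the roots of unity. The sums in \eqref{eqn:lens} approximate it, by the following standard argument (compare \cite{Coleman}). Since $(1-T)^p \equiv 1 - T^p$ modulo $p$, the expression
$$
\ell(T) = \frac1p \log \frac{1-T^p}{(1-T)^p}
$$
defines an element of the $p$-adic completion of $\Z[T,(1-T)^{-1}]$. Its power series is $\sum_{p \nmid j} T^j/j$, and modulo $n$ the coefficients have period $n$. Hence
$$
(1 - T^{nK})\,\ell(T) = \sum_{0<j<nK,\ p \nmid j} \frac{T^j}{j}
$$
holds in $\Z/n[[T]]$, and so in its subring $\Z/n[T,(1-T)^{-1}]$. If $\zeta$ is a root of unity whose order is not a power of $p$, then $1 - \zeta$ is a $p$-adic unit and we may put $T = \zeta$. Taking $\zeta = \chi(h_i)$ and $K = K_i$, we arrive at the following.

\begin{Prop}
\label{prop:lens}
The gyration numbers of $x_z$ are given by \eqref{eqn:lens}. For every character $\chi \colon G \to \bar\Q_p^\times$ whose order is not a power of $p$,
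$$
\chi(W) \equiv (\chi(z)^n - 1) \Big( \log_p \chi(R(L)) - \frac1p \log_p \chi^p(R(L)) \Big) \pmod n .
$$
\end{Prop}

For an arbitrary finite group $G$, define $\log \colon \Wh(G) \to \Q_p[\cl G]$ by requiring
$$
\chi_\rho(\log u) = \log_p \det\rho(u)
$$
for each representation $\rho$ over the algebraic closure of $\Q_p$, with character $\chi_\rho$. Let $\Phi$ be the linear map with $\Phi(g) = g^p$. The Oliver--Taylor logarithm \cite{Oliver} is
$$
\Gamma = (1 - \tfrac1p \Phi)\log .
$$
It is natural in $G$. The operator $1 - \frac1p\Phi$ is invertible, because the eigenvalues of $\Phi$ are zero or roots of unity. Each $\det\rho(u)$ is an algebraic unit, and it is $\pm1$ if $\rho$ is defined over $\Q$. We use three classical facts \cite{Bass, Oliver}.
\begin{itemize}
\item An element $u \in \Wh(G)$ has finite order if and only if all $\det\rho(u)$ are roots of unity.
\item If $G$ is cyclic, then $\Wh(G)$ is torsion free.
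\item The Bass units generate a subgroup of finite index in $\Wh(G)$.
\end{itemize}
Here the \emph{Bass unit} $u_{k,e}(g) \in \Z[\langle g \rangle]^\times$ is defined for $g \in G$ and $k, e \geq 1$ with $k^e \equiv 1$ modulo the order of $g$. It has augmentation $1$, and its value on a character $\chi \neq 1$ of $\langle g \rangle$ is $\big( (\chi(g)^k - 1)/(\chi(g) - 1) \big)^e$. Thus $u_{k,e}(g)^j = u_{k,ej}(g)$. For $e \geq 2$ it is the torsion of a homotopy equivalence from the lens space with all $h_i = g$ to the one with all $h_i = g^k$ \cite[\S 12]{Milnor}.

\section{Relation to Whitehead torsion}

\subsection{Deformation retractions}
Let $M \subset X$ be finite complexes and let $r_s$, $s \in [0,1]$, be a strong deformation retraction of $X$ onto $M$ with $r_0 = \op{id}$. Write $c_y$ for the path $s \mapsto r_s(y)$. Consider Fuller's map
$$
X^n \to X^n, \qquad (y_i)_i \mapsto (r_s(y_{i-1}))_i ,
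$$
with parameter $s \in (0,1)$. We label a fixed point by the loop $\nu$ made of the arcs $c_{y_i}|_{[0,s]}$. This loop is constant if $s = 0$. It is also constant if some $y_i$ lies in $M$, which is the case if $s = 1$. So we obtain an index
$$
\theta_n(X,M) \in \pi_1^{C_n}(LX/X) \cong \pi_1^{C_n}(LM/M).
$$

\begin{Lem}
\label{lem:theta}
The class $\theta_n(X,M)$ depends only on the Whitehead torsion of $(X,M)$. It defines a homomorphism $\theta_n \colon \Wh(\pi_1(M)) \to \pi_1^{C_n}(LM/M)$ that is natural in $M$. Passing to $C_j$-fixed points takes $\theta_n$ to $\theta_{n/j}$.
\end{Lem}
\begin{proof}
Two strong deformation retractions $r$ and $r'$ are joined to $r_sr'_s$ by the homotopies $r_sr'_{us}$ and $r_{us}r'_s$, $u \in [0,1]$. So the index does not depend on $r$.

By \cite[\S\S 6, 21]{Cohen}, $\Wh(\pi_1(M))$ is the group of such pairs $(X,M)$ modulo elementary expansions. The sum is the union over $M$, and a cellular map $M \to M'$ acts by pushout. All fixed points with a nontrivial label lie in $(X \setminus M)^n$, and in a union each of them stays in one of the two pieces. Hence (I2) gives additivity and naturality.

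An elementary expansion $X'$ of $X$ is obtained by attaching $D^k \times [0,1]$ along $D^k \times 0$. Retract $X'$ to $X$ by shrinking the last coordinate, and then apply $r$. In the first stage all periodic points lie in $X$ and have constant loops. In the second stage the maps take values in $X$. By (I2) and (I3) we get $\theta_n(X',M) = \theta_n(X,M)$.

The last claim follows from (I1), since the restriction of Fuller's map to $(X^n)^{C_j}$ is Fuller's map on $X^{n/j}$.
\end{proof}

\subsection{The transformation formula}
Let $x = (v,\gamma)$ be a family on $M$, let $b \in B^n$ and let $\nu \in LM$, with reverse $\bar\nu$. Write $x \cdot \nu$ and $x \cdot \bar\nu$ for the loops obtained by inserting $\gamma(b_i, \nu(\frac in))$ at the point $\nu(\frac in)$, for every $i$. Put $v(b,\nu) = (v(b_i,\nu(\frac in)))_i$. The string product with $n$ copies of $x$, on the first or the second factor of $(\nu,\bar\nu)$, is given by the equivariant maps
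\begin{gather*}
\mu^1_x, \ \mu^2_x \colon B^{\wedge n} \wedge LM/M \to (S^l)^{\wedge n} \wedge Y(M), \\
\mu^1_x(b,\nu) = v(b,\nu) \wedge (x \cdot \nu) \wedge \bar\nu, \qquad \mu^2_x(b,\nu) = v(b,\nu) \wedge \nu \wedge (x \cdot \bar\nu).
\end{gather*}

Let $M \subset X$ and $r$ be as above. The family $x'$ on $X$ that corresponds to $x$ is
$$
v'(b,y) = v(b,r_1y), \qquad \gamma'(b,y) = c_y * \gamma(b,r_1y) * \bar c_y .
$$
We parametrize these loops by $[0,3]$. At $t = 1$ and $t = 2$ the necklace equations are $y_{i+1} = r_1y_i$, so all $y_i$ are equal and lie in $M$. Then $\alpha$ is constant for $t = 1$, and $\beta$ is constant for $t = 2$. By (I2), $\Delta_n(x')$ is a sum of three terms.
\begin{itemize}
\item For $1 < t < 2$ the map $F$ takes values in $M^n$. By (I3) this term is $\Delta_n(x)$.
\item For $t = s \in (0,1)$ the map $F$ is Fuller's map of $r_s$, independently of $b$, and $\alpha = \nu$. The $i$-th arc of $\beta$ is $c_{y_i}|_{[s,1]} * \gamma(b_i,r_1y_i) * \bar c_{y_i}$. It is canonically homotopic to $\overline{c_{y_i}|_{[0,s]}} * \gamma'(b_i,y_i)$. This is a homotopy of labels, since $\nu$ and $v'$ do not change. By (I1) and (I2) the term is $\mu^2_{x'} \circ (\op{id} \wedge \theta_n(X,M))$.
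\item For $t = 3 - s$ the map $F$ is again Fuller's map of $r_s$. Now $\beta = \bar\nu$, and $\alpha$ is canonically homotopic to $x' \cdot \nu$. The parameter runs backwards, so the term is $-\mu^1_{x'} \circ (\op{id} \wedge \theta_n(X,M))$.
\end{itemize}
For a cellular homotopy equivalence $f \colon M \to M'$ we apply this to both ends of the mapping cylinder $X$. The pair $(X,M)$ has torsion $\tau(f)$ and the pair $(X,M')$ has trivial torsion. This proves the following.

\begin{Prop}
\label{prop:transf}
For every homotopy equivalence $f \colon M \to M'$, every family $x$ and every $n \geq 1$,
$$
\Delta_n(f_*x) - f_*\Delta_n(x) = (\mu^2_{f_*x} - \mu^1_{f_*x}) \circ (\op{id} \wedge \theta_n(\tau(f))).
$$
In particular, simple homotopy equivalences commute with all $\Delta_n$, $\delta_n$ and $w_n$.
\end{Prop}

For $n = 1$ this is a form of the formula in \cite{NS, KP}.

\subsection{The correction term}
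Let $p$ be any prime and $n = p^r$. For a finite group $G$, choose a finite complex with fundamental group $G$ and define
$$
\kappa_n = \gyr \theta_n \colon \Wh(G) \to \overline{\Z/n}[\cl G].
$$
Every map from a finite complex to $BG$ factors through a finite skeleton. So by Lemma \ref{lem:theta}, $\kappa_n$ does not depend on the complex and is natural in $G$. For the same reason it computes $\gyr\theta_n$ for any $M$ with a homomorphism $\pi_1(M) \to G$.

\begin{Lem}
\label{lem:kappa}
\begin{enumerate}
\item[i)] We have $\kappa_{pn} \equiv \kappa_n$ modulo $n$. Hence there is a limit $\kappa \colon \Wh(G) \to \bar\Z_p[\cl G]$.
\item[ii)] Let $G$ and $Q$ be finite abelian groups with $p \nmid |Q|$, and let $\res \colon \Wh(G \times Q) \to \Wh(G)$ be the restriction. Then $\kappa(\res U)_a = |Q|\,\kappa(U)_a$ for $a \in G \setminus 1$.
\end{enumerate}
\end{Lem}
\begin{proof}
i) Restrict $\theta_{pn}$ to $C_n = \langle \sigma^p \rangle$. Inflated classes stay inflated, and a monodromy $\sigma^a$ becomes $(\sigma^p)^a$. So the restriction has gyration $\kappa_{pn}$ modulo $n$. To compute it differently, extend $r_s$ to a Euclidean neighbourhood of $X$ by a retraction. For $1 \leq b \leq p$, deform the component $pa+b$ of Fuller's map linearly from $r_s(y_{pa+b-1})$ to $r_s^b(y_{pa})$. This is $C_n$-equivariant, and induction on $b$ shows that the fixed set never changes. The final map factors through the projection to $(y_{pa})_a$. By (I3) its index is that of Fuller's map of $r_s^p$ on $X^n$ (compare \cite{MP}), and the classes of the loops agree. But $r_s^p$ is again a strong deformation retraction, so the gyration is $\kappa_n$.

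ii) Represent $U$ by a pair $(X,M)$. Then $\res U$ is represented by its $Q$-cover $(\hat X,\hat M)$, to which we lift $r$. The fixed points of class $a$ upstairs are the lifts of those of class $a$ downstairs. By (I5), the two indices are related by the transfer of the principal $Q$-covering $L_a\hat X \to L_aX$. The isotropy groups in $C_n$ act trivially on its fibres, because they commute with $Q$ and $p \nmid |Q|$. So the transfer preserves the summands of \eqref{eqn:tD}. On the free summand it replaces $V/C_n$ by a $|Q|$-fold cover.
\end{proof}

We now compute $\kappa$. Consider the natural homomorphism
$$
D = \kappa + \Gamma \colon \Wh(G) \to \Q_p[\cl G]/\Q_p 1 .
$$
We claim that $D = 0$. The target is torsion free, so it is enough to treat a Bass unit $u = u_{k,e}(g)$, with $G = \langle g \rangle$ cyclic of order $m$. We are also free to replace $e$ by a multiple.

Choose a prime $q \nmid pmk$ and a group $Q = \langle z \rangle$ of order $q$. Then $G \times Q$ is cyclic with generator $gz$. Arrange that $e \geq 2$ and $k^e \equiv 1$ modulo $mq$, and put $U = u_{k,e}(gz)$. This is the torsion of a homotopy equivalence $f \colon L \to L'$ of lens spaces with group $G \times Q$. Let $W$ and $W'$ be the elements \eqref{eqn:lens} for the sections $x_z$ on $L$ and $L'$. We let $n$ run through the powers of $p$ with $n \equiv 1$ modulo $q$, so that $z^n = z$. We write $\approx$ for a congruence modulo $n$ that holds after multiplication by a nonzero integer independent of $n$.

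For a section with loops of class $z$, the maps $\mu^1$ and $\mu^2$ send a loop of class $a$ to a pair of classes $(z^na,a^{-1})$ and $(a,z^na^{-1})$, respectively. Compare the coefficients of $a \otimes za^{-1}$ in Proposition \ref{prop:transf}, using Lemma \ref{lem:sections} to replace $f_*x_z$ by $x_z$. This gives
$$
(W' - W)_a \approx \big( (1-z)\,\kappa(U) \big)_a \qquad \text{for } a \notin Q .
$$
Proposition \ref{prop:lens} applies to all characters that are nontrivial on $Q$, and the other characters vanish on $1-z$. Fourier inversion therefore gives
$$
(1-z)(W' - W) \approx -(1-z)^2\,\Gamma(U).
$$
Letting $n \to \infty$, we find that $(1-z)^2D(U)$ vanishes outside $Q$. As $z$ has finite order, $D(U)$ is constant on each coset $aQ \neq Q$.

The projection $G \times Q \to G$ sends $U$ to $u$. Hence $D(u)_a = q\,D(U)_a$ for $a \in G \setminus 1$. On the other hand, $\chi(\res U) = \prod_\psi (\chi\psi)(U)$, where $\psi$ runs through the characters of $Q$. This has two consequences. First, $\log(\res U)$ is $q$ times the part of $\log U$ supported on $G$. The same holds for $\Gamma$, as $q \neq p$. Together with Lemma \ref{lem:kappa} we get $D(\res U)_a = q\,D(U)_a$. Second, $\res U = u_{k,e}(g^q)$ in $\Wh(G)$, because $\prod_\psi (\zeta\psi(z) - 1) = \pm(\zeta^q - 1)$ and $q \nmid k$. Therefore
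$$
D(u_{k,e}(g^q)) = D(u_{k,e}(g)).
$$
The primes $q \nmid pmk$ generate $(\Z/m)^\times$, so $D$ takes the same value on all conjugates of $u$ under $\op{Aut}(G)$. The product of these conjugates has value $\pm1$ on every character, so it is trivial in $\Wh(G)$. Thus $D(u) = 0$, and we have shown the following.

\begin{Prop}
\label{prop:kappa}
For every finite group $G$, every prime $p$, every $\tau \in \Wh(G)$ and every class $g \neq 1$, we have $\kappa(\tau)_g = -\Gamma(\tau)_g$.
\end{Prop}

It remains to know how $\mu^1$ and $\mu^2$ affect gyrations. By Lemma \ref{lem:product} in the appendix, if $p \nmid 2|G|$ they send $g$ to $z^ng \otimes g^{-1}$ and to $g \otimes z^ng^{-1}$. Combining this with Propositions \ref{prop:transf} and \ref{prop:kappa} gives the formula of the introduction.

\begin{Thm}
\label{thm:formula}
Let $f \colon M \to M'$ be a homotopy equivalence of closed manifolds, or of finite complexes, and let $G$ be a finite quotient of their fundamental group. Let $n$ be a power of a prime $p \nmid 2|G|$. Then \eqref{eqn:main} holds for all $x \in \pi_0\E(M)$, with $z = z(x)$ and with $\tau(f)$ taken in $\Wh(G)$.
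\end{Thm}

\subsection{Reidemeister torsion}
Suppose that $G = \pi_1(M)$ is finite, and let $K$ be the kernel of its action on $H_\bullet(\tilde M;\Q)$. If $\rho$ is an irreducible complex representation that is nontrivial on $K$, then $H_\bullet(M;\rho) = 0$. So the Reidemeister torsion $R_\rho(M)$ is defined, and a homotopy equivalence $f$ multiplies it by $\det\rho(\tau(f))$.

\begin{Lem}
\label{lem:center}
Every $z(x)$ is supported on $K$. There is an $x \in \pi_0\E(M)$ with $z(x) = N\sum_{k \in K}k$ for some $N > 0$.
\end{Lem}
\begin{proof}
Let $P_g$ be the space of paths $\omega$ in $\tilde M$ with $\omega(1) = g\,\omega(0)$. Pulling $x$ back to $\tilde M$ and keeping the loops of class $g$ gives a stable map $\tilde M_+ \to (P_g)_+$. Its composite with $\op{ev}_0$ is multiplication by $z(x)_g$ on rational homology. If $z(x)_g \neq 0$, then $\op{ev}_0$ is onto in rational homology. Since $\op{ev}_0 \simeq g \circ \op{ev}_0$, this forces $g \in K$.

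For the second claim let $\hat M = \tilde M/K$. The map $\tilde M \to \hat M$ is a rational homology isomorphism, so the rationalization $\tilde M \to \tilde M_\Q$ extends over $\hat M$. The resulting map $\hat M \to \tilde M_\Q \times BK$ is a rational homology isomorphism on based loop spaces. The constant loop in $\tilde M_\Q$ times $\sum_{k \in K} k$ therefore defines an element of $\pi_0\E(\hat M) \otimes \Q$. Take an integral multiple, and sum over the sheets of $\hat M \to M$.
\end{proof}

\begin{Thm}
\label{thm:detect}
Let $f \colon M \to M'$ be a homotopy equivalence of closed manifolds, or of finite complexes, with finite fundamental group $G$. The following are equivalent.
\begin{enumerate}
\item[i)] $w_n(f_*x) = w_n(x)$ for all $x \in \pi_0\E(M)$ and all prime powers $n$ coprime to $2|G|$.
\item[ii)] $R_\rho(M')/R_\rho(M)$ is a root of unity for every irreducible $\rho$ that is nontrivial on $K$.
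\end{enumerate}
\end{Thm}
\begin{proof}
Let $\tau = \tau(f)$ and $p \nmid 2|G|$. Write $\Gamma(\tau) = \sum_{g \in G}\varphi(g)[g]$ with $\varphi$ a class function. Let $I \subset \Q_p[\cl G]$ correspond to the class functions that are constant on the cosets of $K$. This is the common kernel of the characters of the representations in ii). As $g \mapsto g^p$ is a bijection of $G$ and of $G/K$, the operator $1 - \frac1p\Phi$ maps each of $I$ and $I + \Q_p1$ onto itself.

Assume ii). Then $\log\tau \in I$, and so $\Gamma(\tau) \in I$. For $k \in K$ a change of variables gives
$$
\sum_{g \in G} \varphi(g)\,[kg] \otimes [g^{-1}] = \sum_{g \in G} \varphi(g)\,[g] \otimes [kg^{-1}].
$$
Since $z(x)$ is supported on $K$, the right-hand side of \eqref{eqn:main} vanishes.

Assume i). Take $x$ as in Lemma \ref{lem:center} and a prime $p \nmid 2N|G|$. Then $z^n$ is a $p$-adic unit times $\sum_{k \in K}k$. Up to this unit, the coefficient of a pair $(A,B)$ of nontrivial classes on the right-hand side of \eqref{eqn:main} is
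$$
\big( \varphi(B^{-1}) - \varphi(A) \big) \cdot \#\{ (a,b) \in A \times B \mid ab \in K \}.
$$
This vanishes modulo all powers of $p$. So $\varphi(a) = \varphi(a')$ whenever $a, a' \neq 1$ and $aK = a'K$. Hence $\Gamma(\tau)$, and with it $\log\tau$, lies in $I + \Q_p1$. It follows that there is a constant $c$ with $\log_p\det\rho(\tau) = c\dim\rho$ for all $\rho$ in ii). If $K = 1$ there is nothing to prove. Otherwise the kernel of $\Q[G] \to \Q[G/K]$ is a nonzero rational representation all of whose constituents are of this kind. Its determinant on $\tau$ is $\pm1$, so $c = 0$.
\end{proof}

\begin{Cor}
Suppose that $\pi_1(M)$ is finite and acts trivially on $H_\bullet(\tilde M;\Q)$. Then $f$ preserves the gyration numbers as in i) if and only if $\tau(f)$ has finite order. If in addition $\Wh(\pi_1(M))$ is torsion free, then $f$ commutes with all $\Delta_n$ if and only if $f$ is simple.
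\end{Cor}

\subsection{An example}
\begin{Ex}
\label{ex}
Let $G = \langle t \rangle$ have order $5$. Let $L$ and $L'$ be the $41$-dimensional lens spaces with
$$
R(L) = (t-1)^{21}, \qquad R(L') = (t-1)(t^2-1)^{20}.
$$
They are not isometric. Since $2^{20} \equiv 1$ modulo $5$, there is an orientation-preserving homotopy equivalence $f \colon L \to L'$ with $\tau(f) = u_{2,4}(t)^5$. The group $H_1(LL,L)$ is killed by $5$, so the Dennis trace of $\tau(f)$ vanishes. By \cite[Theorem A]{NS}, $f$ commutes with the string coproduct on homology.

Now take $n = 3$ and $z = t^2$, so that $z^3 = t$. In \eqref{eqn:lens}, each factor $t - 1$ contributes $t - t^2 + t^4 - 1$ to $W$, and each factor $t^2 - 1$ contributes $t^2 - t^4$. The terms $1$ and $t$ drop out, because one of their two loops is contractible. With Lemma \ref{lem:sections} we get, modulo $3$,
$$
w_3(x_z) = 0, \qquad w_3(f_*x_z) = t^2 \otimes t^4 - t^4 \otimes t^2 .
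$$
So $f$ does not commute with $\Delta_3$. We can check this against \eqref{eqn:main}. Modulo $3$ and modulo $1 + t + \dots + t^4$, which does not contribute,
$$
\Gamma(\tau(f)) = \frac{20}{3}\log\frac{(1+t)^3}{1+t^3} = 20\,\frac{t+t^2}{1+t^3} = 1 - t^2 - t^3 .
$$
The right-hand side of \eqref{eqn:main} is then $-(t^3 \otimes t^3 - t^2 \otimes t^4) - (t^4 \otimes t^2 - t^3 \otimes t^3)$, in agreement with the direct count.
\end{Ex}

\section{Spherical space forms}
So far we have used stable homotopy at primes that do not divide the order of the group. For space forms, ordinary homology at the other primes carries the same information. Let $f \colon M \to M'$ be an orientation-preserving homotopy equivalence of closed manifolds of odd dimension $d \geq 3$ whose universal covers are homotopy spheres. Let $G$ be the fundamental group and $\tau = \tau(f)$. For a class $g \neq 1$, write $[\theta_n]_g \in \HH_1(L_gM')$ for the Hurewicz image of the part of $\theta_n(\tau)$ in $L_gM'$.

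\subsection{Homology}
The space of contractible based loops in $M'$ has homology $\Z[u]$, with $u$ of degree $d-1$. The group $G$ acts trivially on it, since deck transformations have degree $1$. Consider the spectral sequence from $H^\bullet(M';\Z[u])$ to the homology of the contractible part of $\E(M')$. The only possible differential on $u$ lands in $H^d(M';\Z u^2) = \Z$. This group injects into the rational cohomology of the universal cover, and there the differential vanishes because an odd sphere is rationally a group. So there is a class
$$
\xi \in H_{d-1}(\E(M')) = H_{2d-1}(LM')
$$
that restricts to $u$. Represent it by a family $x$ of contractible loops and a class $b \in \tilde H_\bullet(B)$.

Assume that $f$ commutes with $\delta_n$. We evaluate Proposition \ref{prop:transf} on $b^{\otimes n}$, take the part in $L_gM' \times L_{g^{-1}}M'$, and project to the first factor. The map $\mu^2_x$ becomes $(b,\nu) \mapsto v(b,\nu) \wedge \nu$. On chains this factors through the $n$-th tensor power of the class in $H^{1-d}(M')$ defined by $v$ and $b$, and that group is zero. The map $\mu^1_x$ becomes an equivariant map
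$$
\mu \colon C_\bullet(L_gM')[n(d-1)] \to C_\bullet(L_gM'),
$$
and we conclude that $\mu$ annihilates $[\theta_n]_g$.

If we forget the action, we can slide the $n$ points of insertion along $\nu$ to $\nu(0)$. Then $\mu$ becomes a map over $M'$, which is multiplication by $u^n$ on the homology of the fibres. That homology is a free $\Z[u]$-module on generators of degree $0$. Hence the cone of $\mu$ has no homology above degree $(n-1)(d-1) + d = n(d-1) + 1$. It follows that $\HH_{n(d-1)+2}$ of the cone is zero, so $\mu$ is injective on $\HH_1(L_gM')$. We have obtained the following.

\begin{Prop}
\label{prop:hurewicz}
If $f$ commutes with $\delta_n$, then $[\theta_n]_g = 0$ for all $g \neq 1$.
\end{Prop}

\subsection{Recovering the logarithm}
Let $p$ be a prime that divides the order of $g$, and let $n = p^r$. We push all classes forward to $L_gBG$. Let $o \in \HH_1(L_gBG)$ be the class of the circle formed by all rotations of one loop.

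\begin{Lem}
\label{lem:order}
If an integer $A$ satisfies $A\,o = 0$, then $n$ divides $|G|A$.
\end{Lem}
\begin{proof}
Let $Z(g)$ be the centralizer of $g$. Apply the transfer of the covering $L_gB\langle g \rangle \to L_gBG$, and then a surjection $\langle g \rangle \to \Z/p$. This sends $o$ to $[Z(g) : \langle g \rangle]$ times the analogous class $o_X$, where $X$ is a component of $LB(\Z/p)$ that belongs to a generator. So it suffices to show that $o_X$ has order $pn$.

We have $X \simeq B(\Z/p)$, and an $S^1$-orbit generates $\pi_1(X)$. Hence $X_{hS^1} \simeq \C P^\infty$, and the circle bundles $X$ and $X_{hC_n}$ over it have Euler classes $p$ and $pn$. Thus $H_1(X_{hC_n}) = \Z/pn$, generated by the fibre, and the norm map $H_1(X_{hC_n}) \to \HH_1(X)$ takes the fibre to $o_X$. By the Gysin sequence, $H_\bullet(X;\F_p)$ is a free module over $H_\bullet(S^1;\F_p)$. So $C_\bullet(X;\F_p)$ is a free module over $C_\bullet(S^1;\F_p)$, and its Tate homology with respect to $C_n$ vanishes. The Tate homology of $C_\bullet(X)$ is killed by $n = p^r$, so it vanishes too. The norm map is therefore an isomorphism.
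\end{proof}

The $C_j$-fixed points of $L_gBG$ are the $j$-fold iterates of the loops in $L_hBG$, for the classes $h$ with $h^j = g$. As $p$ divides the order of $g$, such an $h$ has $j$ times that order. In particular $j$ divides $|G|$. The summand of \eqref{eqn:tD} that belongs to $(j,h)$ maps to $\Z/(n/j)$ by the monodromy. The kernel of this map is killed by $2|G|$, because $L_hBG \simeq BZ(h)$. By Lemma \ref{lem:theta}, the component of $\theta_n(\tau)$ in this summand maps to $\kappa(\tau)_h$.

Let $o(j,h)$ be the circle of rotations of the $j$-fold iterate of a loop of class $h$. It lies in the same summand and has monodromy $1$. Its Hurewicz image satisfies $j\,[o(j,h)] = o$, since $S^1$ covers this circle $j$ times. Choose integers $k_h \equiv \kappa(\tau)_h$ modulo $n$. Then
$$
2|G|^2\,[\theta_n]_g = 2|G|^2\sum_{j,h} k_h\,[o(j,h)] = \Big( 2|G|^2\sum_{j,h}\frac{k_h}{j} \Big)\, o .
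$$
For large $n$, Proposition \ref{prop:kappa} turns the last sum into a telescoping one:
$$
\sum_{j,h}\frac{\kappa(\tau)_h}{j} = -\sum_{i \geq 0}\Big( (\tfrac1p\Phi)^i\,(1 - \tfrac1p\Phi)\log\tau \Big)_g = -(\log\tau)_g .
$$
We now let $n \to \infty$ and use Lemma \ref{lem:order}.

\begin{Prop}
\label{prop:singular}
If $p$ divides the order of $g$, and $[\theta_n]_g = 0$ for all powers $n$ of $p$, then the coefficient of $g$ in the $p$-adic logarithm $\log\tau$ is zero.
\end{Prop}

\subsection{Classification}
\begin{Thm}
\label{thm:spaceforms}
Let $f \colon M \to M'$ be an orientation-preserving homotopy equivalence of closed smooth or PL manifolds of odd dimension $d \geq 3$ whose universal covers are homotopy spheres.
\begin{enumerate}
\item[i)] If $f$ commutes with all $\delta_n$ on $H_{2d-1}(LM)$, then $\tau(f)$ has finite order.
\item[ii)] If $\pi_1(M)$ is cyclic, then $f$ commutes with all $\delta_n$ if and only if $f$ is simple.
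\item[iii)] If $M$ and $M'$ are spherical space forms of curvature $1$, then $f$ commutes with all $\delta_n$ if and only if $f$ is homotopic to an isometry.
\end{enumerate}
\end{Thm}
\begin{proof}
i) The assignment $\chi_\rho \mapsto \det\rho(\tau)$ extends to a linear map from the rational span of the characters of $G$ to $\C^\times \otimes \Q$. We must show that it is zero. By Propositions \ref{prop:hurewicz} and \ref{prop:singular}, for each prime $p$ the $p$-adic logarithm of $\tau$ is supported on elements of order prime to $p$. So the map kills every virtual character that vanishes on those elements. It also kills the regular character. Let $1_p$ be the indicator function of the elements whose order has smallest prime factor $p$. By Artin's induction theorem it is a rational combination of characters. Any character $\chi$ is the sum of the $\chi \cdot 1_p$ and a rational multiple of the regular character, so the map is zero.

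ii) This follows from i) and Proposition \ref{prop:transf}, as $\Wh(G)$ is torsion free.

iii) Isometries are simple, so they commute with the $\delta_n$. Conversely, suppose that $f$ commutes with them. Use $f$ to identify the fundamental groups, and write $M = S(V)/G$ and $M' = S(V')/G$. For a cyclic subgroup $H$, the lift $S(V)/H \to S(V')/H$ of $f$ has torsion of finite order by i), and hence is simple. By the simple homotopy classification of lens spaces \cite[\S 30]{Cohen}, $V$ and $V'$ are isomorphic as real representations of $H$. So they have the same character on $G$, and there is an isometry $M \to M'$ that induces the same map as $f$ on $\pi_1$. Two maps $M \to M'$ with this property have degrees congruent modulo $|G|$, and they are homotopic if their degrees are equal \cite{Olum}. This settles the case $|G| > 2$. If $|G| \leq 2$, we can correct the degree by a reflection.
\end{proof}

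\appendix
\section{Fixed points and products}

\subsection{The fixed point index}
\label{app:index}
We use Dold's index of a parametrized map \cite{Dold1, Dold2} in its equivariant form \cite{Ulrich}. Let $K$ be a finite pointed $C_n$-complex, $X$ an equivariant Euclidean neighbourhood retract, and $Y$ a pointed space of the equivariant homotopy type of a CW complex. Suppose we are given an invariant open set $U \subset (K \setminus *) \times X$ and an equivariant map $F \colon U \to X$. Let $\Fix F = \{ (k,y) \mid F(k,y) = y \}$. A \emph{label} is a pointed equivariant map $\lambda \colon (\Fix F)^+ \to Y$ from the one-point compactification.

After composing $F$ with a retraction, we may assume that $X$ is open in a representation $E$. The compact spaces $\{ |y - F(k,y)| \leq \varepsilon \}^+$ have intersection $(\Fix F)^+$. So, up to homotopy, $\lambda$ extends to one of them, and any two extensions become homotopic when $\varepsilon$ is made smaller. The index is the class in $\{K,Y\}^{C_n}$ of the collapse map
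$$
K \wedge S^E \to (D_\varepsilon(E)/\partial) \wedge Y, \qquad (k,y) \mapsto (y - F(k,y)) \wedge \lambda(k,y).
$$
It has the following properties.
\begin{enumerate}
\item[(I1)] It is natural in $K$ and $Y$, and hence invariant under homotopies of $(F,\lambda)$. It is compatible with smashing $K$ and $Y$ with a further parameter space, with restriction to subgroups, and with passage to the fixed points of a subgroup.
\item[(I2)] It does not change if $U$ is shrunk to an invariant open set that contains all fixed points with nontrivial label. It is additive for disjoint unions.
\item[(I3)] Two composites $F_2F_1$ and $F_1F_2$ have the same index if their labels correspond. In particular, if $F$ takes values in a smaller neighbourhood retract, the index may be computed there.
\item[(I4)] If $K \setminus *$ and $X$ are manifolds and the fixed point equation is transverse, the index is the Pontryagin--Thom class of $(\Fix F,\lambda)$, framed by the derivative of $y - F(k,y)$.
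\item[(I5)] Let $Y = \Lambda_+$, and let $\hat F$ be a lift of $F$ to an equivariant finite covering $\hat X \to X$. Suppose that $\Fix\hat F \to \Fix F$ is pulled back along $\lambda$ from an equivariant finite covering $\hat\Lambda \to \Lambda$. Then the index of $\hat F$, with labels in $\hat\Lambda_+$, is the transfer of the index of $F$.
\end{enumerate}
Properties (I1), (I2) and (I4) can be read off from the collapse map. For (I3), Dold's argument applies without change. The map $(y,y') \mapsto (F_2y',F_1y)$ deforms linearly to $(F_2F_1y,F_1y)$, and then to $(F_2F_1y,0)$, and the fixed sets are canonically homeomorphic throughout. The last map has the index of $F_2F_1$, and the situation is symmetric. This also shows that the index does not depend on $E$. For (I5), embed $\hat X$ over $X$ in $X \times E'$ with a tubular neighbourhood. Near the fixed set, the $E'$-coordinate of the collapse map is then homotopic to the offset from the nearest sheet, which is the map that defines the transfer.

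\subsection{String product}
Let $G$ be a finite quotient of $\pi_1(M)$, let $x \in \pi_0\E(M)$ and put $z = z(x)$. For a class $g$, the formula $(b,\nu) \mapsto v(b,\nu) \wedge [x \cdot \nu]$ defines an equivariant stable map $(L_gM)_+ \to (\cl G)_+$.

\begin{Lem}
\label{lem:product}
Let $n$ be a power of a prime $p \nmid 2|G|$. This map sends $\theta \in \pi_1^{C_n}((L_gM)_+)$ to a class with gyration $\gyr(\theta)\,z^ng$. The same holds with $x \cdot \bar\nu$ and $z^ng^{-1}$.
\end{Lem}
\begin{proof}
By \eqref{eqn:tD} we may assume that $\theta$ is represented by $V \to L_gM$ with $V/C_n$ connected. Replace $V/C_n$ by its connected $2|G|$-fold cover. Up to $2$-torsion this multiplies $\theta$ by $2|G|$, so it multiplies both sides by a unit. Since $n$ is prime to $2|G|$, each component of $V$ is replaced by its connected $2|G|$-fold cover.

Now the map $V \to M$, $\nu \mapsto \nu(0)$, lifts to the $G$-cover of $M$. Choose a lift. Then $x$ restricts to a stable map $V_+ \to G_+$. It is homotopic to the constant map $z$, because $\pi_1^s(G_+)$ has exponent $2$. As $\nu(\frac in) = (\sigma^i\nu)(0)$, all $n$ points of insertion have been lifted. The $i$-th arc of $\nu$ has holonomy $a(\sigma^i\nu)$, for a locally constant function $a \colon V \to G$. So our stable map $V_+ \to (\cl G)_+$ is the composite of $\op{id} \wedge z^{\wedge n}$ with
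$$
(\nu,g_0,\dots,g_{n-1}) \mapsto [\,g_0\,a(\nu)\,g_1\,a(\sigma\nu)\cdots g_{n-1}\,a(\sigma^{n-1}\nu)\,].
$$
It factors through $\pi_0(V) = C_n/H$, where $H$ is the stabilizer of a component $V_0$. It is therefore given by elements $S_c$, $c \in \cl G$, of the Burnside ring of $H$. Since $z$ is central, their cardinalities satisfy $\sum_c |S_c|\,c = z^ng$.

It remains to see that multiplication by an $H$-set $H/H'$ multiplies the gyration by $[H:H']$. The product is represented by $C_n \times_{H'} V_0$. If $H' \neq 1$, this is a cover of $V$ of degree $[H:H']$, which is free if $V$ is free and inflated if $V$ is inflated. The claim follows in this case. If $H' = 1$, it is free with trivial monodromy. On the other hand $\gyr[V]$ lies in the subgroup $H$ of $C_n = \Z/n$, and so it is killed by $|H|$. The proof for $\bar\nu$ is the same.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bass} H.~Bass, \emph{The Dirichlet unit theorem, induced characters, and Whitehead groups of finite groups}, Topology 4 (1966), 391--410.

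\bibitem{BHM} M.~B\"okstedt, W.-C.~Hsiang and I.~Madsen, \emph{The cyclotomic trace and algebraic $K$-theory of spaces}, Invent. Math. 111 (1993), 465--539.

\bibitem{BK} M.~Boyle and W.~Krieger, \emph{Periodic points and automorphisms of the shift}, Trans. Amer. Math. Soc. 302 (1987), 125--149.

\bibitem{ChasSullivan} M.~Chas and D.~Sullivan, \emph{String topology}, arXiv:math/9911159.

\bibitem{Clivio} J.~Clivio, \emph{The Goresky--Hingston coproduct on based loop spaces}, arXiv:2510.23812.

\bibitem{Cohen} M.~M.~Cohen, \emph{A course in simple-homotopy theory}, Graduate Texts in Mathematics 10, Springer, 1973.

\bibitem{CJ} R.~L.~Cohen and J.~D.~S.~Jones, \emph{A homotopy theoretic realization of string topology}, Math. Ann. 324 (2002), 773--798.

\bibitem{CKS} R.~L.~Cohen, J.~R.~Klein and D.~Sullivan, \emph{The homotopy invariance of the string topology loop product and string bracket}, J. Topol. 1 (2008), 391--408.

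\bibitem{Coleman} R.~Coleman, \emph{Dilogarithms, regulators and $p$-adic $L$-functions}, Invent. Math. 69 (1982), 171--208.

\bibitem{Crabb} M.~C.~Crabb, \emph{Loop homology as fibrewise homology}, Proc. Edinb. Math. Soc. 51 (2008), 27--44.

\bibitem{tD} T.~tom Dieck, \emph{Transformation groups}, de Gruyter, 1987.

\bibitem{Dold1} A.~Dold, \emph{The fixed point index of fibre-preserving maps}, Invent. Math. 25 (1974), 281--297.

\bibitem{Dold2} A.~Dold, \emph{The fixed point transfer of fibre-preserving maps}, Math. Z. 148 (1976), 215--244.

\bibitem{Fuller} F.~B.~Fuller, \emph{The existence of periodic points}, Ann. of Math. 57 (1953), 229--230.

\bibitem{GN} R.~Geoghegan and A.~Nicas, \emph{Parametrized Lefschetz--Nielsen fixed point theory and Hochschild homology traces}, Amer. J. Math. 116 (1994), 397--446.

\bibitem{GH} M.~Goresky and N.~Hingston, \emph{Loop products and closed geodesics}, Duke Math. J. 150 (2009), 117--209.

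\bibitem{KP} L.~Kenigsberg and N.~Porcelli, \emph{Obstructions to homotopy invariance of loop coproduct via parametrised fixed-point theory}, arXiv:2407.13662.

\bibitem{MP} C.~Malkiewich and K.~Ponto, \emph{Periodic points and topological restriction homology}, arXiv:1811.12871.

\bibitem{Milnor} J.~Milnor, \emph{Whitehead torsion}, Bull. Amer. Math. Soc. 72 (1966), 358--426.

\bibitem{Naef} F.~Naef, \emph{The string coproduct ``knows'' Reidemeister/Whitehead torsion}, arXiv:2106.11307.

\bibitem{NRW} F.~Naef, M.~Rivera and N.~Wahl, \emph{String topology in three flavours}, arXiv:2203.02429.

\bibitem{NS} F.~Naef and P.~Safronov, \emph{Simple homotopy invariance of the loop coproduct}, arXiv:2406.19326.

\bibitem{Oliver} R.~Oliver, \emph{Whitehead groups of finite groups}, London Math. Soc. Lecture Note Series 132, Cambridge University Press, 1988.

\bibitem{Olum} P.~Olum, \emph{Mappings of manifolds and the notion of degree}, Ann. of Math. 58 (1953), 458--480.

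\bibitem{Sullivan} D.~Sullivan, \emph{String topology: background and present state}, arXiv:0710.4141.

\bibitem{Sumoto} I.~Sumoto, \emph{Homotopy non-invariance of the string cobracket}, arXiv:2605.10273.

\bibitem{Ulrich} H.~Ulrich, \emph{Fixed point theory of parametrized equivariant maps}, Lecture Notes in Mathematics 1343, Springer, 1988.

\end{thebibliography}

\end{document}
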